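\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=1.3in,right=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bK}{\mathbf K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\ab}{\mathrm{ab}}

\begin{document}

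\title[A Virtual Frobenius Formula]{A Virtual Frobenius Formula for Free-by-Cyclic Groups and Random Branched Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a non-elementary locally quasiconvex hyperbolic group which is virtually free-by-cyclic. We find a finite index subgroup $H$ with asymptotically $|S|^{1-\chi(H)}$ homomorphisms to every large nonabelian finite simple group $S$. We obtain an asymptotic formula for the subgroup growth of $H$, and show that its representation varieties in all simply connected complex semisimple groups are irreducible, of the expected dimension, and have rational singularities. This last property characterizes the locally quasiconvex hyperbolic groups among free-by-cyclic groups. The results apply to all non-cyclic one-relator groups with torsion, to one-relator groups with negative immersions, to convex cocompact Kleinian groups of infinite covolume, and asymptotically almost surely to random branched covers of $2$-complexes.
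\end{abstract}

\maketitle

\section{Introduction}

The enumeration of covering spaces began with Hurwitz and Frobenius. For a finite group $K$, put $\zeta_K(s)=\sum_{\chi\in\Irr K}\chi(1)^{-s}$. If $\pi_g$ is the fundamental group of a closed orientable surface of genus $g$, the Frobenius--Mednykh formula says that
\begin{equation}\label{eq:frob}
|\Hom(\pi_g,K)|=|K|^{2g-1}\,\zeta_K(2g-2).
\end{equation}
M\"uller--Puchta \cite{MuP} used it to determine the subgroup growth of surface groups. Liebeck--Shalev \cite{LS04,LS05} used it to count maps to finite simple groups and to study representation varieties. Aizenbud--Avni \cite{AA16} related it to the singularities of these varieties, which they proved to be rational in large genus (see also Budur \cite{Bu}). It is also the starting point for the theory of random covers of closed surfaces (Magee--Puder \cite{MaP}).

The formula exists because a surface can be cut up along circles, and characters diagonalize the operation of gluing along a circle. Its extensions depend on the same mechanism. They include Fuchsian groups \cite{LS04,LS05}, torus knot groups (Baker--Petri \cite{BP}), and one-relator groups whose relator is a long product of words in disjoint letters (Larsen--Shalev--Tiep \cite{LST}). All of these virtually split over cyclic subgroups. For random presentations there are results of Becker--Breuillard--Varj\'u, conditional on the generalized Riemann hypothesis, in which the target is fixed and the relators grow; see \cite{BG}. These methods do not apply to a single generic one-relator group with varying targets.

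Cho--Lafont--Skipper \cite{CLS} recently introduced random branched covers of $2$-complexes, and proved that their fundamental groups are small cancellation groups. Since a heavily branched cover of a surface is a surface of large genus, one can ask whether these groups also share the finer properties that follow from \eqref{eq:frob}. We show that, up to finite index, they do. The reason has nothing to do with small cancellation, and applies to a much larger class.

\begin{thm}
Let $G$ be a non-elementary hyperbolic group which is locally quasiconvex and virtually free-by-cyclic. Then $G$ has a free-by-cyclic subgroup $H$ of finite index with the following properties, where $r=1-\chi(H)$.
\begin{enumerate}
\item As $S$ ranges over the nonabelian finite simple groups and $|S|\to\infty$,
\[|\Hom(H,S)|\sim|S|^{r},\]
and the proportion of these homomorphisms that are surjective tends to $1$.
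\item Let $c=|H^2(H;\F_2)|$. As $N\to\infty$ we have $|\Hom(H,\Sym(N))|\sim c\,(N!)^r$, and the number of subgroups of index $N$ in $H$ is asymptotic to $c\,N\,(N!)^{r-1}$.
\item For every simply connected semisimple group $\bG$ over an algebraically closed field, the scheme $\Hom(H,\bG)$ is an irreducible local complete intersection of dimension $r\dim\bG$. Over $\C$ it is reduced and has rational singularities.
\end{enumerate}
\end{thm}

By a \emph{free-by-cyclic} group we mean a finitely generated group $F\rtimes\Z$, where $F$ is a nontrivial free group, possibly of infinite rank. A hyperbolic group is \emph{locally quasiconvex} if all its finitely generated subgroups are quasiconvex. Among free-by-cyclic groups, our hypotheses are necessary:

\begin{theorem}\label{thm:converse}
Let $H$ be free-by-cyclic. Suppose that, for every $N$, the scheme $\Hom(H,\mathrm{SL}_N(\C))$ is reduced and irreducible of dimension $(1-\chi(H))(N^2-1)$. Then $H$ is hyperbolic and locally quasiconvex.
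\end{theorem}

Work of Kielak--Linton \cite{KL,KL3} and Linton \cite{Li1} shows that many familiar groups satisfy the hypotheses.

\begin{cor}\label{cor:examples}
The conclusions of the Main Theorem hold for:
\begin{itemize}
\item every one-relator group with torsion on at least two generators;
\item every non-cyclic one-relator group with negative immersions, and hence a generic one-relator group on at least three generators;
\item every non-elementary convex cocompact Kleinian group of infinite covolume;
\item asymptotically almost surely, the fundamental group of a random branched cover of an acceptable $2$-complex.
\end{itemize}
\end{cor}

Apply part (2) to subgroups of index $\lfloor N/[G:H]\rfloor$ in $H$. Stirling's formula then gives a statement about $G$ itself.

\begin{cor}\label{cor:growth}
If $G$ is as in the Main Theorem, then the number of subgroups of index at most $N$ in $G$ is at least $e^{-O(N)}(N!)^{-\chi(G)}$.
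\end{cor}

For $G=\langle x_1,\dots,x_k\mid w^m\rangle$, with $k,m\geq2$ and $w$ not a proper power, the exponent is $k-1-1/m$. Three features of the Main Theorem deserve mention:
\begin{itemize}
\item one subgroup $H$ serves for all targets, of every rank and characteristic;
\item $G$ need not virtually split over a cyclic subgroup, and no character values are used, only the growth of character degrees;
\item passing to a finite index subgroup cannot be avoided (Section \ref{sec:remarks}).
\end{itemize}

The proof expresses the number of homomorphisms as the trace of a power of a transfer operator. This operator is essentially a product of two conditional expectations, associated with two free factors of a free group. The main new ingredient is Proposition \ref{prop:mixing}. It says that if the conjugates of the two factors intersect trivially then, on any cover of large girth, the product has polynomially decaying singular values. The cover does not depend on the target group.

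Section \ref{sec:prelim} collects background, and Section \ref{sec:mixing} proves the mixing estimate. The Main Theorem and Theorem \ref{thm:converse} are proved in Section \ref{sec:proof}, and Corollary \ref{cor:examples} in Section \ref{sec:examples}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Free-by-Cyclic Groups}

Let $G=F\rtimes\langle t\rangle$ be free-by-cyclic, and write $\psi(f)=t^{-1}ft$. We use three known results.
\begin{enumerate}
\item[(F1)] $G$ is residually finite (Baumslag \cite{Ba}).
\item[(F2)] For a suitable choice of $t$, there are a finitely generated subgroup $B\leq F$ and free factors $J$ and $J'=\psi(J)$ of $B$ such that
\begin{equation}\label{eq:hnn}
G=\langle B,t\mid t^{-1}at=\psi(a),\ a\in J\rangle.
\end{equation}
This is Linton's refinement \cite[Theorem 4.1]{Li2} of a theorem of Feighn--Handel \cite{FH}.
\item[(F3)] $G$ is hyperbolic and locally quasiconvex if and only if no nontrivial finitely generated free factor of $F$ has a $\psi$-periodic conjugacy class \cite[Corollary 1.2]{Li1}.
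\end{enumerate}
By (F2), $G$ has a finite $2$-dimensional classifying space, and $\chi(G)=\rk J-\rk B$. In particular $G$ has an aspherical presentation with $1-\chi(G)$ more generators than relators.

A \emph{free factor system} of $F$ is a finite set of conjugacy classes of nontrivial finitely generated subgroups, with representatives $A_1,\dots,A_m$ such that $A_1*\dots*A_m$ is a free factor of $F$. The next lemma is a form of the relative acylindricity established in \cite{Li1}. We include the short argument.

\begin{lemma}\label{lem:dichotomy}
Let $G$ be free-by-cyclic.
\begin{enumerate}
\item If $G$ is hyperbolic and locally quasiconvex, then a finite index subgroup of $G$ has a splitting \eqref{eq:hnn} with $\rk B\geq\rk J+2$ and
\begin{equation}\label{eq:disjoint}
J\cap bJ'b^{-1}=1\qquad\text{for all }b\in B.
\end{equation}
\item Otherwise, $F$ has a nonempty $\psi$-invariant free factor system.
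\end{enumerate}
\end{lemma}

\begin{proof}
Put $B_i=\psi^i(B)$ and $J_i=\psi^i(J)$. Then $F$ is the amalgam
\[\cdots*_{J_0}B_0*_{J_1}B_1*_{J_2}\cdots.\]
Each $J_i$ is a free factor of $F$ and of every finite subamalgam containing it. From the Bass--Serre tree, a subgroup that is conjugate into the subamalgams on both sides of $J_i$ is conjugate into $J_i$.

For $n\geq1$, let $\mathcal F_n$ be the set of conjugacy classes of the nontrivial subgroups $J_0\cap fJ_nf^{-1}$ with $f\in F$. By the Kurosh subgroup theorem, $\mathcal F_n$ is a free factor system with at most $\rk J$ members. Each member of $\mathcal F_{n+1}$ is conjugate into a member of $\mathcal F_n$. Let $\mathcal S$ be the set of conjugacy classes of nontrivial free factors of $F$ that are conjugate into $J_n$ for all $n\geq0$. Descending chains of finitely generated free factors stabilize. So by K\"onig's lemma, if $\mathcal S$ is empty then $\mathcal F_n$ is empty for all large $n$.

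Suppose $\mathcal S$ is nonempty, and let $A\leq J_0$ represent a member of maximal rank. Free factors are malnormal, so $A$ lies in a unique conjugate of each $J_n$. The intersections of these conjugates with $J_0$ form a descending chain. It stabilizes at a member of $\mathcal S$ containing $A$, hence at $A$. Thus $[A]\in\mathcal F_n$ for all large $n$. It follows that the members of $\mathcal S$ of maximal rank are finite in number and form a free factor system. Since $\psi^{-1}$ maps $\mathcal S$ injectively into itself and preserves rank, this system is invariant.

Conversely, a nontrivial finitely generated free factor with periodic conjugacy class is conjugate into finite subamalgams arbitrarily far out in both directions, so it belongs to $\mathcal S$. By (F3), therefore, $G$ is hyperbolic and locally quasiconvex exactly when $\mathcal S$ is empty. This proves (2).

In case (1), choose $n\geq2$ with $\mathcal F_n$ empty. The group $F\rtimes\langle t^n\rangle$ splits with base $B_0*_{J_1}\dots*_{J_{n-1}}B_{n-1}$ and associated subgroups $J_0,J_n$, and \eqref{eq:disjoint} holds. By (F3), $F$ has infinite rank, so $\rk B>\rk J$. The new base therefore has rank at least $\rk J+n$.
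\end{proof}

\subsection{Cocycles}\label{sec:cocycles}

Let $K$ be a finite group, and let a finitely generated group $L$ act on the right on a finite set $Q$. We write $\Omega(L)$ for the set of \emph{cocycles}, that is, maps $c\colon Q\times L\to K$ with $c(q,gh)=c(q,g)c(qg,h)$. The \emph{gauge group} $K^Q$ acts by
\[(u\cdot c)(q,g)=u(q)\,c(q,g)\,u(qg)^{-1}.\]
If the action on $Q$ is transitive and $L_0$ is the stabilizer of $q_0$, then
\begin{equation}\label{eq:shapiro}
c\mapsto c(q_0,\cdot)|_{L_0}\quad\text{maps $\Omega(L)$ onto $\Hom(L_0,K)$, with fibers of size $|K|^{|Q|-1}$.}
\end{equation}
All $L^2$-spaces are taken with respect to uniform probability measures. Let $\cH(L)\subset L^2(\Omega(L))$ be the space of gauge invariant functions.

Now let $B$ be free on a finite basis $\cX$. Let $\Gamma$ be the Schreier graph of its action on $Q$, with edge set $\cE=Q\times\cX$. Then $\Omega(B)=K^{\cE}$: a cocycle is a labeling of the edges, a reversed edge has the inverse label, and $c(q,b)$ is the product of the labels along the path from $q$ that reads $b$.

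If $J$ is a free factor of $B$, the restriction map $\Omega(B)\to\Omega(J)$ is a coordinate projection in a suitable basis. Pullback therefore embeds $\cH(J)$ isometrically in $\cH(B)$. We write $P_J$ for the orthogonal projection of $\cH(B)$ onto the image.

\subsection{Character Degrees}

For a nonabelian finite group $K$, let $d(K)$ be the least degree of a nonlinear irreducible character. For real $D\geq1$, put
\[R_K(D)=\sum_{\chi(1)\leq D}\chi(1)^2,\qquad \varphi_D=\sum_{\chi(1)\leq D}\chi(1)\chi.\]
For a unitary representation $U$ of $K$, the operator $\mathbb E_{\kappa\in K}\,\varphi_D(\kappa)U(\kappa)$ is the orthogonal projection onto the sum of the irreducible subrepresentations of dimension at most $D$. We call it the \emph{$D$-cutoff} of $U$.

For $e\in\cE$, let $\Pi_e(D)$ be the $D$-cutoff for the action of $K$ on $L^2(\Omega(B))$ that multiplies the label of $e$ on the left. Since $\varphi_D$ is central, these projections commute with the gauge group. They also commute with one another, and their product $\Pi(D)$ has rank $R_K(D)^{|\cE|}$ on $L^2(\Omega(B))$.

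\begin{proposition}[Liebeck--Shalev \cite{LS04,LS05}]\label{prop:LS}
For finite quasisimple groups $K$ we have $\zeta_K(2)\to1$ as $|K|\to\infty$. Also $\zeta_{\Sym(N)}(2)\to2$ as $N\to\infty$.
\end{proposition}

\section{Mixing Between Free Factors}\label{sec:mixing}

In this section $J$ and $J'$ are free factors of a finitely generated nonabelian free group $B$, and satisfy \eqref{eq:disjoint}. We fix a basis $\cX$ of $B$ containing a basis of $J'$. Our goal is the following.

\begin{proposition}\label{prop:mixing}
There are integers $g$ and $\ell$ with the following property. Suppose $B$ acts on a finite set $Q$ whose Schreier graph has girth at least $g$. Then for every finite group $K$ and every $D\geq1$,
\[\big\|(1-\Pi(D))\,P_{J'}P_J\big\|\leq\ell\,|\cE|\,D^{-1/\ell}.\]
\end{proposition}

\subsection{Two averaging operators}

The analytic input is a consequence of Schur orthogonality. It is a relative of the mixing inequalities for quasirandom groups of Gowers \cite{Go} and Derksen--Viola \cite{DV}.

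\begin{lemma}\label{lem:two}
Let $K\times K\times K$ act unitarily on a finite dimensional Hilbert space. Let $E$ and $E'$ be the averaging operators of the subgroups $\{(\kappa,\kappa,1)\}$ and $\{(\kappa,1,\kappa)\}$. If $\Pi$ is the $D$-cutoff of the first factor, then $\|(1-\Pi)E'E\|\leq1/D$.
\end{lemma}

\begin{proof}
It suffices to show that $\|E'E\|\leq1/d$ on an irreducible representation $\rho\otimes\alpha\otimes\beta$, where $d=\dim\rho$. Choose an orthonormal basis for $\rho$. Then $E$ and $E'$ become $d\times d$ matrices, with operator entries
\[a_{ij}=\mathbb E_\kappa\,\rho_{ij}(\kappa)\,(\alpha(\kappa)\otimes1),\qquad b_{ij}=\mathbb E_\kappa\,\rho_{ij}(\kappa)\,(1\otimes\beta(\kappa)).\]
The functions $\sqrt d\,\rho_{ij}$ are orthonormal. For every vector $y$, Bessel's inequality gives
\[\sum_{i,j}\|b_{ij}y\|^2\leq\frac{\|y\|^2}{d},\qquad\sum_{i,j}\|a_{ij}^*y\|^2\leq\frac{\|y\|^2}{d}.\]
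Every $a_{jm}$ commutes with every $b_{ij}$. So for vectors $v=(v_i)$ and $w=(w_m)$, the Cauchy--Schwarz inequality gives
\[|\langle E'Ew,v\rangle|=\Big|\sum_{i,j,m}\langle b_{ij}w_m,a_{jm}^*v_i\rangle\Big|\leq\frac{\|w\|\,\|v\|}{d}.\qedhere\]
\end{proof}

\subsection{Partitions of the boundary}

Let $\cT$ be the Cayley tree of $(B,\cX)$, with boundary $\partial B$. The \emph{shadow} of an oriented edge is the set of endpoints of the rays that begin with it. Write $\Lambda J$ for the limit set of $J$. Call a clopen subset of $\partial B$ \emph{$J$-saturated} if each translate $b\Lambda J$ is contained in it or disjoint from it. These sets form a Boolean algebra.

\begin{lemma}\label{lem:partitions}
There are finite partitions $\cP$ and $\cP'$ of $\partial B$, into $J$-saturated and $J'$-saturated sets respectively, with the following property. For each $x\in\cX$, the shadow $C_x$ of the edge from $1$ to $x$ is a union of sets $A\cap A'$ with $A\in\cP$ and $A'\in\cP'$.
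\end{lemma}

\begin{proof}
For finitely generated subgroups of a free group, the limit set of an intersection is the intersection of the limit sets. By \eqref{eq:disjoint}, translates of $\Lambda J$ are disjoint from translates of $\Lambda J'$.

Let $\xi\neq\eta$ be points of $\partial B$. After possibly exchanging the roles of $J$ and $J'$, no translate of $\Lambda J$ contains both. Consider the Cayley tree for a basis of $B$ extending a basis of $J$. Its line from $\xi$ to $\eta$ contains an edge whose label is not in $J$. The two shadows of this edge are $J$-saturated, and they separate $\xi$ from $\eta$.

By compactness, finitely many saturated sets of the two kinds separate all pairs in $\bigcup_xC_x\times(\partial B\setminus C_x)$. Let $\cP$ and $\cP'$ be the partitions generated by those of each kind.
\end{proof}

\subsection{The mixing estimate}

We now let each part of $\cP$ and $\cP'$ act on cocycles. The actions are modeled on Whitehead automorphisms. The girth hypothesis provides enough room to define all of them at once.

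\begin{proof}[Proof of Proposition \ref{prop:mixing}]
Let $\Sigma\subset\cT$ be the ball of radius $R\geq1$ about $1$, and let $I$ be the set of edges leaving $\Sigma$, oriented outward. Their shadows partition $\partial B$. Choose $R$ so that this partition refines $\cP$ and $\cP'$. We may then regard $\cP$ and $\cP'$ as partitions of $I$, and each $C_x$ as a subset of $I$. Put $\ell=|I|$ and $g=2R+3$.

Fix an edge $e=(q,x)$ of $\Gamma$. The covering map $b\mapsto qb$ embeds the ball of radius $R+1$ in $\Gamma$, and we identify $\Sigma$ and $I$ with their images. For a cocycle $c$ and a vertex $v$ of $\Sigma$, let $h_v$ be the product of the labels along the path in $\Sigma$ from the center to $v$. An element $(\kappa_i)\in K^I$ acts on $\Omega(B)$ by
\[c(i)\longmapsto h_{v(i)}^{-1}\,\kappa_i\,h_{v(i)}\,c(i)\qquad(i\in I),\]
where $v(i)$ is the initial vertex of $i$, and leaves all other labels unchanged. This is a group action, because the $h_v$ do not change.

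For $A\subset I$, let $\kappa_A\in K^I$ be equal to $\kappa$ on $A$ and to $1$ elsewhere. Let $E_A$ be the averaging operator, and $\Pi_A(D)$ the $D$-cutoff, of the action $\kappa\mapsto\kappa_A$. A gauge transformation $u$ conjugates the action of $\kappa_A$ to that of $(u(q)\kappa u(q)^{-1})_A$. Hence $E_A$ and $\Pi_A(D)$ preserve $\cH(B)$. Put
\[E=\prod_{A\in\cP}E_A,\qquad E'=\prod_{A'\in\cP'}E_{A'}.\]
Each is a product of commuting orthogonal projections.

We will use the following observation twice. An edge of $\Sigma$ from $v$ to $v'$ has label $h_v^{-1}h_{v'}$. So its label is unchanged by a gauge transformation which, at both of its endpoints, is given by
\begin{equation}\label{eq:gauge}
u(v)=h_v^{-1}\kappa h_v.
\end{equation}

\medskip
\noindent{\bf Fact 1:} $EP_J=P_J$ and $P_{J'}E'=P_{J'}$ on $\cH(B)$.
\medskip

By symmetry and by taking adjoints, it suffices to show that for $A\in\cP$ the cocycles $c$ and $\kappa_Ac$ have gauge equivalent restrictions to $J$. We may assume $J\neq1$. Let $\cT_J\subset\cT$ be the convex hull of $\Lambda J$. Form the graph
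\[\Gamma_J=(Q\times\cT_J)/J,\qquad j\cdot(p,y)=(pj^{-1},jy).\]
It immerses in $\Gamma$ by $[p,b]\mapsto pb$, so labelings pull back to it. Fix a vertex $b_0$ of $\cT_J$. For $j\in J$, the segment from $b_0$ to $jb_0$ gives a path in $\Gamma_J$ from $[p,b_0]$ to $[pj,b_0]$. The product of the labels along this path is
\[c(p,b_0)^{-1}\,c(p,j)\,c(pj,b_0).\]
It is therefore enough to show that the pullbacks of $c$ and $\kappa_Ac$ differ by a gauge transformation of $\Gamma_J$.

A component of the preimage of $\Sigma$ in $\Gamma_J$ is a copy of $\Sigma\cap b\cT_J$ for some $b\in B$. The edges leaving it are the edges of $I$ that lie in $b\cT_J$. The shadow of each of these meets $b\Lambda J$, because $\cT_J$ has no leaves. Since $A$ is saturated, either all of these edges lie in $A$ or none do. Use \eqref{eq:gauge} on the components of the first kind, and the identity at all other vertices of $\Gamma_J$. This transforms the pullback of $c$ into that of $\kappa_Ac$.

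\medskip
\noindent{\bf Fact 2:} $\Pi_e(D)=\Pi_{C_x}(D)$ on $\cH(B)$.
\medskip

Start from $c$, and replace $c(e)$ by $\kappa c(e)$. Then apply the gauge transformation given by \eqref{eq:gauge} at the vertices of $\Sigma$ beyond $e$, with $h_v$ computed from $c$. This restores the label of $e$, and the result is $\kappa_{C_x}c$. Averaging against $\varphi_D$ proves the claim.

\medskip
\noindent{\bf Fact 3:} $\|(1-\Pi_{C_x}(D))E'E\|\leq\ell D^{-1/\ell}$.
\medskip

Let $A\in\cP$ and $A'\in\cP'$. Every part of either partition contains $A\cap A'$ or is disjoint from it. So the cutoffs of $A\cap A'$ commute with every factor of $E$ and $E'$. Apply Lemma \ref{lem:two} to the three commuting actions given by $A\cap A'$, $A\setminus A'$ and $A'\setminus A$. We obtain
\[\big\|(1-\Pi_{A\cap A'}(D^{1/\ell}))E'E\big\|\leq\big\|(1-\Pi_{A\cap A'}(D^{1/\ell}))E_{A'}E_A\big\|\leq D^{-1/\ell}.\]
By Lemma \ref{lem:partitions}, $C_x$ is a disjoint union of at most $\ell$ sets $A\cap A'$. A tensor product of at most $\ell$ representations of dimension at most $D^{1/\ell}$ has dimension at most $D$. Hence the common range of the corresponding commuting cutoffs lies in the range of $\Pi_{C_x}(D)$. Summing the estimates proves Fact 3.

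\medskip
Finally, $P_{J'}$ averages over the labels of the edges $(p,y)$ with $y\in\cX\setminus J'$, so it commutes with $\Pi_e(D)$. Facts 1 and 2 give
\[(1-\Pi_e(D))P_{J'}P_J=P_{J'}\,(1-\Pi_{C_x}(D))\,E'E\,P_J.\]
Apply Fact 3 and sum over $e\in\cE$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

Let $G$ be as in the Main Theorem. The hypotheses pass to finite index subgroups. By Lemma \ref{lem:dichotomy}, we may assume that $G$ is free-by-cyclic and is given by \eqref{eq:hnn}, where \eqref{eq:disjoint} holds and $\rk B\geq\rk J+2$. For a finite index subgroup $H$ and a finite group $K$, put
\[Z_H(K)=\frac{|\Hom(H,K)|}{|K|^{1-\chi(H)}}.\]
All three parts of the Main Theorem will follow from the next statement.

\begin{theorem}\label{thm:count}
For every integer $s\geq1$ there are a finite index subgroup $H\leq G$, a finitely generated nonabelian free subgroup $L\leq H$, and a constant $C$ with the following property. Let $K$ be a nonabelian finite group with
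\begin{equation}\label{eq:hyp}
|K^{\ab}|\leq2\qquad\text{and}\qquad\sum_{\chi(1)>1}\chi(1)^{-s}\leq1.
\end{equation}
Then
\[|Z_H(K)-Z_H(K^{\ab})|\leq C/d(K).\]
If moreover $K$ is perfect, then the restriction to $L$ of a uniformly random element of $\Hom(H,K)$ is within $C/d(K)$ of uniform in total variation.
\end{theorem}

\subsection{The transfer operator}

By (F1), there is a finite quotient $Q$ of $G$ in which every nontrivial element of $B$ of length less than $g$ survives. Let $G$ act on $Q$ by right multiplication. Then Proposition \ref{prop:mixing} applies. For $n$ coprime to $|Q|$, the map $G\to Q\times\Z/n\Z$ is onto, where the second coordinate is the exponent sum of $t$. Let $H_n$ be its kernel.

Define $p,p'\colon\Omega(B)\to\Omega(J)$ by
\[p(c)(q,a)=c(q,a),\qquad p'(c)(q,a)=c(qt,\psi(a)).\]
The identity $at=t\psi(a)$ shows that $p'(c)$ is a cocycle. The map $p'$ is restriction to $J'$, followed by a bijection $\Omega(J')\to\Omega(J)$ that respects gauge orbits. So pullback by $p$ and $p'$ gives isometries
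\[V,V'\colon\cH(J)\to L^2(\Omega(B)),\]
whose images are the ranges of $P_J$ and $P_{J'}$. Our transfer operator is the contraction
\[T=(V')^*V\colon\cH(J)\to\cH(J).\]
It has the same nonzero singular values as $P_{J'}P_J=V'TV^*$. The next lemma is the usual gluing formula of gauge theory with finite structure group.

\begin{lemma}\label{lem:trace}
$Z_{H_n}(K)=\tr T^n$.
\end{lemma}

\begin{proof}
By \eqref{eq:hnn}, a cocycle of $G$ on $Q\times\Z/n\Z$ amounts to a cyclic sequence of pairs $(c_i,u_i)\in\Omega(B)\times K^Q$ satisfying
\begin{equation}\label{eq:glue}
p(c_i)=u_i\cdot p'(c_{i+1})\qquad(i\in\Z/n\Z).
\end{equation}
Here $u_i(q)$ is the value of the cocycle at $((q,i),t)$. By \eqref{eq:shapiro}, there are $|K|^{n|Q|-1}|\Hom(H_n,K)|$ such sequences.

The operator $W=V(V')^*$ on $L^2(\Omega(B))$ has kernel
\[W(c,c')=|\Omega(J)|\cdot\mathbb P_{u\in K^Q}\big[p(c)=u\cdot p'(c')\big].\]
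Consequently
\[\tr T^n=\tr W^n=\mathbb E_{(c_i)}\prod_iW(c_i,c_{i+1})=\Big(\frac{|\Omega(J)|}{|\Omega(B)|}\Big)^n\,\frac{|\Hom(H_n,K)|}{|K|}.\]
The first factor on the right is $|K|^{n|Q|(\rk J-\rk B)}=|K|^{\chi(H_n)}$.
\end{proof}

\begin{example}
Take $B=\langle a,b,c\rangle$, $J=\langle a\rangle$ and $\psi(a)=a[b,c]$, so that $G=\pi_2$. If the construction is carried out with $Q$ trivial, then $\cH(J)$ is the space of class functions and $T\chi=\chi(1)^{-2}\chi$. Lemma \ref{lem:trace} becomes \eqref{eq:frob} in genus $n+1$. In general we cannot diagonalize $T$, and Proposition \ref{prop:mixing} takes the place of this computation.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm:count}]
The constants below depend on $G$, $Q$ and $s$, but not on $K$.

Call a function of a cocycle \emph{abelian} if it depends only on the induced $K^{\ab}$-valued cocycle. The orthogonal projection onto abelian functions is a conditional expectation, and is defined without reference to a basis. In suitable bases, each of $p$ and $p'$ is a coordinate projection. So $V$ and $V'$ intertwine the projections onto abelian functions. Hence $T$ is an orthogonal direct sum $T_{\ab}\oplus T_0$, where $T_{\ab}$ is the transfer operator for $K^{\ab}$. By Lemma \ref{lem:trace},
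\begin{equation}\label{eq:difference}
Z_{H_n}(K)-Z_{H_n}(K^{\ab})=\tr T_0^n.
\end{equation}

We first bound the operator norm of $T_0$. For $1\leq D<d(K)$, the operator $\Pi(D)$ is the projection onto abelian functions. If $f$ is orthogonal to the abelian functions, then so is $V'T_0f=P_{J'}P_JVf$. Letting $D$ increase to $d(K)$ in Proposition \ref{prop:mixing}, we obtain
\begin{equation}\label{eq:norm}
\|T_0\|\leq\ell\,|\cE|\,d(K)^{-1/\ell}.
\end{equation}

Next let $\sigma_1\geq\sigma_2\geq\cdots$ be the singular values of $T$. By \eqref{eq:hyp}, $R_K(D)\leq3D^{s+2}$. Proposition \ref{prop:mixing} approximates $P_{J'}P_J$ by an operator of rank at most $R_K(D)^{|\cE|}$. Therefore
\[\sigma_j\leq\ell\,|\cE|\,D^{-1/\ell}\qquad\text{whenever }j>(3D^{s+2})^{|\cE|}.\]
Put $m_0=2\ell(s+2)|\cE|$. Since also $\sigma_j\leq1$, we get $\sigma_j^{m_0}\leq C_1j^{-2}$ for all $j$. Write $\|\cdot\|_1$ for the trace norm. For $m\geq m_0+\ell$, H\"older's inequality for Schatten norms and \eqref{eq:norm} give
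\begin{equation}\label{eq:tracenorm}
\|T_0^m\|_1\leq\|T_0\|^{\ell}\sum_j\sigma_j^{m_0}\leq C_2/d(K).
\end{equation}
Fix $n>m_0+\ell$ coprime to $|Q|$, and put $H=H_n$. The first assertion follows from \eqref{eq:difference} and \eqref{eq:tracenorm}.

Now suppose $K$ is perfect, and choose a solution of \eqref{eq:glue} uniformly at random. The law of $c_0$ has density proportional to $c\mapsto W^n(c,c)$. The abelian functions are now the constants, so
\[W^n=VT^{n-1}(V')^*\]
has kernel equal to $1$ plus the kernel of $VT_0^{n-1}(V')^*$. By the singular value decomposition, the restriction of a kernel to the diagonal has $L^1$-norm at most the trace norm of its operator. So \eqref{eq:tracenorm} shows that $c_0$ is within $O(1/d(K))$ of uniform.

Let $L=H\cap B$, which has finite index in $B$. By \eqref{eq:shapiro}, our random solution yields a uniformly random homomorphism $H\to K$. Its restriction to $L$ is $c_0(1,\cdot)|_L$. Applying \eqref{eq:shapiro} to the $B$-orbit of $1\in Q$ shows that this restriction is uniform when $c_0$ is uniform.
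\end{proof}

From now on, $H$ is the subgroup given by Theorem \ref{thm:count} for $s=746$, and $r=1-\chi(H)\geq2$. This value of $s$ is needed only for rational singularities.

\subsection{Simple and symmetric groups}

By Proposition \ref{prop:LS}, all large nonabelian simple groups $S$ satisfy \eqref{eq:hyp}, and $d(S)\to\infty$. Hence $Z_H(S)\to1$. The images of two basis elements of $L$ are asymptotically independent and uniform. Two uniform elements generate $S$ with probability tending to $1$, by Dixon \cite{Di}, Kantor--Lubotzky \cite{KaL} and Liebeck--Shalev \cite{LS95}. This proves part (1).

In the same way, $Z_H(\Sym(N))\to Z_H(\Z/2\Z)$. Since
\[r=\dim H^1(H;\F_2)-\dim H^2(H;\F_2),\]
the limit is $c$. Put $h_N=|\Hom(H,\Sym(N))|$. The proportion of intransitive actions is at most
\[\sum_{k=1}^{N-1}\binom Nk\frac{h_kh_{N-k}}{h_N}=O\Big(\sum_{k=1}^{N-1}\binom Nk^{1-r}\Big)=O(1/N).\]
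Each subgroup of index $N$ is the stabilizer of the point $1$ in exactly $(N-1)!$ transitive actions. This proves part (2).

\subsection{Representation varieties}

We pass from point counts to geometry, following Liebeck--Shalev \cite{LS05} for irreducibility and Aizenbud--Avni \cite{AA18} for singularities.

\begin{lemma}\label{lem:LW}
Let $\bK$ be a smooth connected affine algebraic group of positive dimension over $\F_p$. Suppose that $\zeta_{\bK(\F_q)}(746)\to1$ as $q\to\infty$ through powers of $p$. Then $\Hom(H,\bK)$ is a geometrically irreducible local complete intersection of dimension $r\dim\bK$.
\end{lemma}

\begin{proof}
A presentation of $H$ with $a$ generators and $a-r$ relators exhibits $\Hom(H,\bK)$ as a fiber of a morphism $\bK^a\to\bK^{a-r}$. So every geometric component has dimension at least $r\dim\bK$, and the scheme is a local complete intersection if equality holds for all of them. The hypothesis implies that $\bK(\F_q)$ is eventually perfect and satisfies \eqref{eq:hyp}, and that $d(\bK(\F_q))\to\infty$. By Theorem \ref{thm:count},
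\[|\Hom(H,\bK(\F_q))|\sim q^{r\dim\bK}.\]
Restrict to those $q$ over which all components are defined. The Lang--Weil estimate shows that there is exactly one component, and that it has dimension $r\dim\bK$.
\end{proof}

Regard $\bG$ as a Chevalley group scheme over $\Z$. For large $q$, the group $\bG(\F_q)$ is a product of a fixed number of quasisimple groups, so $\zeta_{\bG(\F_q)}(2)\to1$. Lemma \ref{lem:LW} proves part (3) in positive characteristic. For a scheme of finite type over $\Z$, the dimension and the number of geometric components of the generic fiber agree with those of almost all closed fibers. This gives the first assertion of part (3) in characteristic zero as well.

For the singularities we use two theorems.
\begin{itemize}
\item (Musta\c t\u a \cite{Mu}) A reduced irreducible local complete intersection over $\C$ has rational singularities if and only if all its jet schemes are irreducible.
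\item (Aizenbud--Avni \cite[Theorem B]{AA16}) For $g\geq374$ and every complex semisimple group $\bG$, the scheme $\Hom(\pi_g,\bG)$ has rational singularities.
\end{itemize}
Let $\bG_m$ be the smooth group scheme with $\bG_m(R)=\bG(R[\epsilon]/\epsilon^{m+1})$. Its fibers are connected, of dimension $(m+1)\dim\bG$. For any finitely presented group $\pi$, the $m$th jet scheme of $\Hom(\pi,\bG)$ is $\Hom(\pi,\bG_m)$.

Take $g=374$. By \eqref{eq:frob} and the argument just given, $\Hom(\pi_g,\bG)$ is an irreducible local complete intersection of dimension $(2g-1)\dim\bG$. The two theorems show that $\Hom(\pi_g,\bG_m)$ is irreducible over $\C$. Its dimension is then $(2g-1)\dim\bG_m$, as one sees over the smooth locus. For fixed $m$, the same holds in every large characteristic $p$. Now \eqref{eq:frob} and the Lang--Weil estimate give
\[\zeta_{\bG_m(\F_q)}(746)\to1\]
along the powers of each such $p$. By Lemma \ref{lem:LW}, $\Hom(H,\bG_m)$ is geometrically irreducible of dimension $(m+1)r\dim\bG$ in every large characteristic, and hence over $\C$.

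The case $m=1$ shows that a general tangent space of $\Hom(H,\bG)$ has dimension $r\dim\bG$. So the scheme is generically smooth, and being a local complete intersection it is reduced. Musta\c t\u a's theorem now shows that it has rational singularities. This completes the proof of the Main Theorem.\qed

\subsection{The converse}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
Write $H=F\rtimes\langle t\rangle$, and suppose the conclusion fails. By Lemma \ref{lem:dichotomy}, $F$ has a nonempty invariant free factor system $[A_1],\dots,[A_m]$. Fix $1\neq a\in A_1$. By (F1), there is a representation $H\to\mathrm{SL}_N(\C)$ in which $a$ has trace $0$: take two copies of the regular representation of a finite quotient in which $a$ survives.

Let $\rho$ be a smooth point of $\Hom(H,\mathrm{SL}_N(\C))$, and let $\mathfrak g$ be its adjoint module. The tangent space at $\rho$ is $Z^1(H,\mathfrak g)$. An aspherical presentation gives
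\[\dim Z^1(H,\mathfrak g)-\dim H^2(H,\mathfrak g)=(1-\chi(H))\dim\mathfrak g.\]
So $H^2(H,\mathfrak g)=0$. By the Wang sequence, $t-1$ is then surjective on $H^1(F,\mathfrak g)$.

A cocycle on a free group can be prescribed freely on a basis. Hence restriction maps $H^1(F,\mathfrak g)$ onto
\[M=\bigoplus_iH^1(A_i,\mathfrak g).\]
The kernel is $t$-invariant, because the system is. Thus $t-1$ is surjective on $M$. Since $M$ is finite dimensional, $t-1$ is also injective. Classes restricted from $H$ are fixed by $t$, so they vanish in $M$.

Every tangent vector at $\rho$ therefore restricts to a coboundary on $A_1$. So the function $\rho\mapsto\tr\rho(a)$ has zero derivative on the smooth locus, and is constant on our reduced irreducible variety. But it takes the value $N$ at the trivial representation and the value $0$ elsewhere, a contradiction.
\end{proof}

\section{Random Branched Covers and Other Examples}\label{sec:examples}

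We now prove Corollary \ref{cor:examples}. One-relator groups with torsion or with negative immersions are virtually free-by-cyclic \cite{KL}, and are hyperbolic and locally quasiconvex \cite[Theorem 1.4]{Li1}. Negative immersions is generic on three or more generators; see the introduction of \cite{KL}. Convex cocompact Kleinian groups of infinite covolume are locally quasiconvex by a theorem of Thurston \cite[Proposition 7.1]{Mo}. They have rational cohomological dimension at most two, so they are virtually free-by-cyclic by \cite{KL3}. It remains to treat branched covers.

\subsection{Thin small cancellation complexes}

Call a polygonal $2$-complex \emph{$\Delta$-thin} if its attaching maps traverse each edge at most $\Delta$ times in total, where $\Delta\geq1$. We use the geometric $C'(\lambda)$ condition of \cite{CLS}, which excludes proper powers and repeated cells, and we require the attaching maps to be immersions.

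\begin{proposition}\label{prop:thin}
Let $Y$ be a finite connected $\Delta$-thin $C'(\lambda)$ complex with $\lambda\leq1/(12\Delta^2)$ and $\chi(Y)<0$. Then $\pi_1(Y)$ satisfies the hypotheses of the Main Theorem.
\end{proposition}

\begin{proof}
The complex is aspherical, and $\pi_1(Y)$ is hyperbolic and non-elementary. It is locally quasiconvex because $3\lambda\Delta<1$, by McCammond--Wise \cite{MW} (see \cite[Theorem 1.3]{MPW}). It is virtually compact special by Wise \cite{Wi} and Agol \cite{Ag}. By \cite[Theorem 1.1]{KL}, a hyperbolic virtually compact special group of dimension at most two is virtually free-by-cyclic if its second $\ell^2$-Betti number vanishes. So it suffices to bound the boundary map from below on finitely supported real $2$-chains $z$ in the universal cover $\widetilde Y$.

We first use the perimeter method of \cite{MW}. Take a finite connected subcomplex $Y_0\subset\widetilde Y$ supporting $z$. Its \emph{perimeter} is the number of pairs $(f,e)$, where $f$ is a cell not in $Y_0$ and $e$ is an edge of $\partial f$ lying in $Y_0$. Suppose that a cell $f$ outside $Y_0$ has a boundary arc longer than $(1-3\lambda)|\partial f|$ in $Y_0$. Then adding $f$ lowers the perimeter, since $3\lambda\Delta<1-3\lambda$. After finitely many additions, no such cell remains. Greendlinger's lemma now shows that $Y_0$ is simply connected. As a subcomplex of a contractible $2$-complex, it is contractible.

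Suppose $Y_0$ has $m\geq1$ cells. Its $1$-skeleton has rank $m$. After pruning leaves, it therefore consists of at most $3m$ arcs whose interior vertices have degree two. Cell boundaries embed in $\widetilde Y$, and each arc lies on at most $\Delta$ cells. So some cell $f$ has a boundary made of at most $3\Delta$ arcs. An arc shared with another cell is part of a piece. Thus $f$ shares fewer than $\varepsilon|\partial f|$ edges with the other cells, where $\varepsilon=3\Delta\lambda\leq1/(4\Delta)$. Collapse $f$ through a free edge, and repeat. Reversing the order of removal, we have ordered the cells so that each $f$ shares fewer than $\varepsilon|\partial f|$ edges with earlier cells.

Put $\nu^2=\sum_f|\partial f|\,z_f^2$. Write $\partial z=y+y'$, where $y$ records at each edge the contribution of the first cell containing it. Then
\[\|y\|^2\geq(1-\varepsilon)\nu^2\geq\tfrac34\nu^2,\qquad\|y'\|^2\leq\Delta\varepsilon\nu^2\leq\tfrac14\nu^2.\]
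Hence $\|\partial z\|\geq\nu/3\geq\|z\|/3$.
\end{proof}

\subsection{Random branched covers}

By \cite[Section 5.1]{CLS}, it is enough to consider an acceptable presentation complex $X$. It has at least two generators. Its relators $r_i$ are cyclically reduced and are not proper powers, and none is conjugate to another or to the inverse of another. The random branched cover $X(\sigma)$ is obtained from a uniformly random labeled $n$-fold cover of the $1$-skeleton, by attaching a disk along each connected lift of each relator. It is $\Delta$-thin for $\Delta=\sum|r_i|$.

Put $\lambda=1/(12\Delta^2)$. The main theorem of \cite{CLS} produces a $C'(\lambda)$ complex by collapsing the short cells of $X(\sigma)$. We go through that construction, in order to keep track of thinness and of backtracking.

An \emph{overlap} is a path that is read in two different ways along cell boundaries. There is an integer $P$ such that all overlaps, in all the $X(\sigma)$, have length less than $P$ \cite[Sections 2.2 and 3.4]{CLS}. Call a cell \emph{short} if its length is at most $L_0=6P/\lambda$. Asymptotically almost surely, the following hold.
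\begin{enumerate}
\item The short cells are embedded and pairwise disjoint, and the total number of cells is $o(n)$. Both follow from \cite[Section 3.5]{CLS}, where the number of cells of bounded index is shown to be bounded in probability.
\item Every connected subgraph with at most $2L_0+10P$ edges has rank at most one. Indeed, a fixed labeled graph with $v$ vertices and $e$ edges has $O(n^{v-e})$ copies on average.
\end{enumerate}
Collapse each short cell to a point, and tighten the remaining attaching maps. The result $Y$ is $\Delta$-thin and homotopy equivalent to $X(\sigma)$, and $\chi(Y)<0$.

Consider the boundary of a cell that is not short. By (2), its successive meetings with short cells are separated by more than $10P$ edges. At each meeting, fewer than $P$ edges are collapsed and fewer than $P$ pairs of edges cancel, since both arise from overlaps. So the new boundary has length greater than $L_0/2$, and the points at which it was altered are more than $8P$ apart. A piece of length $3P$ in $Y$ would contain at most one altered point from each of its two occurrences. It would then contain an overlap of length $P$ in $X(\sigma)$, which is impossible. Hence $Y$ satisfies $C'(\lambda)$, and Proposition \ref{prop:thin} completes the proof of Corollary \ref{cor:examples}.\qed

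\section{Concluding Remarks}\label{sec:remarks}

\subsection{The finite index subgroup is needed}

The group $G=\langle x,y,z\mid x^4y^4z^4\rangle$ has negative immersions, and $1-\chi(G)=2$. The equation $x^4=1$ has $(N!)^{3/4-o(1)}$ solutions in $\Alt(N)$, so
\[|\Hom(G,\Alt(N))|\geq(N!)^{9/4-o(1)}.\]
Thus the Main Theorem can fail with $H=G$. The same example shows that the lower bound in Corollary \ref{cor:growth} need not be the true growth rate of $G$, although it is the true rate for $H$.

\subsection{The free-by-cyclic hypothesis}

Abdenbi and Wise have conjectured that every infinite locally quasiconvex hyperbolic group is virtually the mapping torus of a free group. As Linton points out in the introduction of \cite{Li1}, this would make such groups virtually free-by-cyclic. The Main Theorem would then hold for all non-elementary locally quasiconvex hyperbolic groups.

\subsection{Uniformly random covers}

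Part (2) of the Main Theorem counts the $N$-sheeted covers of a classifying space for $H$, and shows that almost all are connected. For surfaces, the corresponding count was the first step toward the local statistics of random covers \cite{MaP}. We have not addressed those statistics here. It would be interesting to know whether $H$ can be chosen so that every nontrivial element has a bounded expected number of fixed points under a uniformly random homomorphism $H\to\Sym(N)$.

\begin{thebibliography}{99}

\bibitem{Ag} I. Agol, \emph{The virtual Haken conjecture} (with an appendix by I. Agol, D. Groves and J. Manning), Doc. Math. 18 (2013), 1045--1087.

\bibitem{AA16} A. Aizenbud and N. Avni, \emph{Representation growth and rational singularities of the moduli space of local systems}, Invent. Math. 204 (2016), 245--316.

\bibitem{AA18} A. Aizenbud and N. Avni, \emph{Counting points of schemes over finite rings and counting representations of arithmetic lattices}, Duke Math. J. 167 (2018), 2721--2743.

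\bibitem{BP} E. Baker and B. Petri, \emph{Statistics of finite degree covers of torus knot complements}, arXiv:2005.11956.

\bibitem{Ba} G. Baumslag, \emph{Finitely generated cyclic extensions of free groups are residually finite}, Bull. Austral. Math. Soc. 5 (1971), 87--94.

\bibitem{BG} E. Breuillard and I. Glazer, \emph{Word maps and random words}, arXiv:2502.00417.

\bibitem{Bu} N. Budur, \emph{Rational singularities, quiver moment maps, and representations of surface groups}, arXiv:1809.05180.

\bibitem{CLS} H. Cho, J.-F. Lafont and R. Skipper, \emph{Small cancellation for random branched covers of groups}, arXiv:2511.00364.

\bibitem{DV} H. Derksen and E. Viola, \emph{Quasirandom groups enjoy interleaved mixing}, arXiv:2206.10603.

\bibitem{Di} J. D. Dixon, \emph{The probability of generating the symmetric group}, Math. Z. 110 (1969), 199--205.

\bibitem{FH} M. Feighn and M. Handel, \emph{Mapping tori of free group automorphisms are coherent}, Ann. of Math. 149 (1999), 1061--1077.

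\bibitem{Go} W. T. Gowers, \emph{Quasirandom groups}, Combin. Probab. Comput. 17 (2008), 363--387.

\bibitem{KaL} W. M. Kantor and A. Lubotzky, \emph{The probability of generating a finite classical group}, Geom. Dedicata 36 (1990), 67--87.

\bibitem{KL} D. Kielak and M. Linton, \emph{Virtually free-by-cyclic groups}, Geom. Funct. Anal. 34 (2024); arXiv:2302.11500.

\bibitem{KL3} D. Kielak and M. Linton, \emph{Group rings of three-manifold groups}, Proc. Amer. Math. Soc. 152 (2024).

\bibitem{LST} M. Larsen, A. Shalev and P. H. Tiep, \emph{The probabilistic Waring problem for finite simple groups}, Ann. of Math. 190 (2019), 561--608.

\bibitem{LS95} M. W. Liebeck and A. Shalev, \emph{The probability of generating a finite simple group}, Geom. Dedicata 56 (1995), 103--113.

\bibitem{LS04} M. W. Liebeck and A. Shalev, \emph{Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks}, J. Algebra 276 (2004), 552--601.

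\bibitem{LS05} M. W. Liebeck and A. Shalev, \emph{Fuchsian groups, finite simple groups and representation varieties}, Invent. Math. 159 (2005), 317--367.

\bibitem{Li1} M. Linton, \emph{The geometry of subgroups of mapping tori of free groups}, arXiv:2510.03145.

\bibitem{Li2} M. Linton, \emph{Embedding finitely generated free-by-cyclic groups in \{finitely generated free\}-by-cyclic groups}, arXiv:2510.10178.

\bibitem{MaP} M. Magee and D. Puder, \emph{The asymptotic statistics of random covering surfaces}, Forum Math. Pi 11 (2023), e15.

\bibitem{MPW} E. Mart\'inez-Pedroza and D. T. Wise, \emph{Local quasiconvexity of groups acting on small cancellation complexes}, arXiv:1009.3407.

\bibitem{MW} J. P. McCammond and D. T. Wise, \emph{Coherence, local quasiconvexity, and the perimeter of $2$-complexes}, Geom. Funct. Anal. 15 (2005), 859--927.

\bibitem{Mo} J. W. Morgan, \emph{On Thurston's uniformization theorem for three-dimensional manifolds}, in: The Smith Conjecture, Academic Press, 1984, 37--125.

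\bibitem{MuP} T. W. M\"uller and J.-C. Puchta, \emph{Character theory of symmetric groups and subgroup growth of surface groups}, J. London Math. Soc. 66 (2002), 623--640.

\bibitem{Mu} M. Musta\c t\u a, \emph{Jet schemes of locally complete intersection canonical singularities}, Invent. Math. 145 (2001), 397--424.

\bibitem{Wi} D. T. Wise, \emph{Cubulating small cancellation groups}, Geom. Funct. Anal. 14 (2004), 150--214.

\end{thebibliography}

\end{document}
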